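# Flow-augmentation in O(k) steps, and weighted Multicut in time k^{O(k)}

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim, Masařík, Pilipczuk, Sharma and Wahlström showed that a minimum-weight multicut of cardinality at most $k$ can be found in time $2^{\mathrm{poly}(k)}n^{O(1)}$, for a polynomial of large unspecified degree. We give a deterministic algorithm with running time $2^{O(k\log k)}n^{O(1)}$, matching the best bound known without weights. We also solve weighted Directed Subset Feedback Vertex Set in time $2^{O(k\log^2k)}n^{O(1)}$. The previous exponents were $O(k^8\log k)$ with weights and $O(k^2\log k)$ without. Both results rest on a new, short proof of directed flow-augmentation, which lowers its overhead from $2^{O(k^4\log k)}n^{o(1)}$ to $2^{O(k\log k)}n^{o(1)}$.

## 1. Introduction

In each problem below, the input specifies an integer $k$ and a set of deletable vertices or edges, with nonnegative integer weights $w$ written in binary. The task is to find a solution of minimum weight among those of cardinality at most $k$, or to report that there is none.

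- **Multicut.** Given an undirected graph and a set of terminal pairs, meet every path that joins a terminal pair.
- **Group Feedback Vertex Set (GFVS).** Given a group-labelled undirected graph, meet every cycle whose label is not the identity.
- **Directed Subset Feedback Vertex Set (DSFVS).** Given a digraph with some arcs coloured red, meet every directed cycle that contains a red arc. Directed Feedback Vertex Set is the case where all arcs are red.

The notation $O^*$ hides a polynomial in the input length whose degree does not depend on $k$.

### Previous results

Kim, Masařík, Pilipczuk, Sharma and Wahlström [13] proved that these three weighted problems are fixed-parameter tractable. Their bound for Multicut is $O^*(2^{\mathrm{poly}(k)})$, and the bound for its initial branching stage alone is $2^{O(k^4\log k)}$.

Their algorithms use the directed flow-augmentation of Kim, Kratsch, Pilipczuk and Wahlström [10]. Its randomized form succeeds with probability $2^{-O(k^4\log k)}$. Its deterministic form has $2^{O(k^4\log k)}(\log n)^{O(k^3)}$ branches. The exponent $O(k^4\log k)$ is still the one quoted in late 2026 [1, 14]. An exponent $O(k\log k)$ is known for edge cuts in undirected graphs [11].

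Without weights, fixed-parameter tractability is due to [3, 15] for Multicut and to [4] for DSFVS. The fastest known algorithms for both are due to Chu, Liu, Lokshtanov, Peng, Tian and Xiao [5]. They push solutions towards important separators, which does not preserve weight.

| Problem | Best known, unweighted | Best known, weighted | This paper, weighted |
|---|---|---|---|
| Multicut | $2^{O(k\log k)}$ [5] | $2^{\mathrm{poly}(k)}$ [13] | $2^{O(k\log k)}$ |
| DSFVS | $2^{O(k^2\log k)}$ [5] | $2^{O(k^8\log k)}$ [13] | $2^{O(k\log^2k)}$ |
| GFVS | $4^k$ [9] | $2^{\mathrm{poly}(k)}$ [13] | $2^{O(k\log k)}$ |
| Directed $st$-Cut | polynomial | $2^{O(k^4\log k)}$ [10] | $2^{O(k\log k)}$ |

### New results

All our algorithms are deterministic.

**Theorem 1.** Weighted Multicut, with vertex or edge deletions, can be solved in time $O^*(2^{O(k\log k)})$.

**Theorem 2.** Weighted DSFVS, with vertex or arc deletions, can be solved in time $O^*(2^{O(k\log^2k)})$.

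Theorem 2 is an improvement even for unit weights. Both problems contain Vertex Cover, so under the Exponential Time Hypothesis the exponents are optimal up to the logarithmic factors.

For a digraph $D$ with unit capacities, let $D+A$ be obtained by adding the arcs of $A$ with infinite capacity. Throughout, $n$ is the number of vertices plus the number of edges of the graph at hand.

**Theorem 3 (flow-augmentation).** Given a digraph $D$, vertices $s\ne t$ and an integer $k$, one can compute in time $O^*(2^{O(k\log k)})$ a family of $(k\log n)^{O(k)}$ sets $A\subseteq V(D)^2$ with the following property. Every inclusion-minimal $st$-cut of size at most $k$ is a minimum $st$-cut of $D+A$ for some $A$ in the family.

**Corollary 4.** The weighted versions of undirected Multiway Cut, GFVS, Directed $st$-Cut and Almost 2-SAT can be solved in time $O^*(2^{O(k\log k)})$.

For weighted Almost 2-SAT, the previous bound was $O^*(2^{\mathrm{poly}(k)})$ [12].

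### Method and credit

Section 2 distributes the arcs of an unknown cut among linearly ordered lists, using $O(k)$ guesses. Being a cut then becomes a set of monotone binary constraints on positions in the lists. Section 3 optimizes over such constraints. Sections 4 and 5 apply this to Multicut and DSFVS. In both cases a direct application would involve a cut of size $\Theta(k^2)$, and the work lies in avoiding that cost.

Several ingredients have precedents. Chains of non-dominated connecting paths, and filtering candidates until two orders agree, are used in [10]. The dynamic program of Lemma 6 follows the contraction-sequence method of [7, 2]. Twin-width was combined with flow-augmentation in [8]. The network of Section 5 is adapted from [13]. All these steps are proved below in the form needed.

### Conventions

We assume $k,n\ge2$, and logarithms are binary. By distinguishing whether $\log n\le m^2$, one gets
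$$(\log n)^m\le m^{2m}\cdot 2^{\sqrt{\log n}\,\log\log n}=m^{2m}n^{o(1)}.\tag{1}$$

To *guess* means to branch over all possibilities. Our optimization algorithms test the candidate from each branch and return the lightest feasible one. It therefore suffices to analyse the branch in which all guesses are correct.

We use iterative compression [16]. Add the vertices one at a time and solve each induced subinstance. If one has no solution, neither does the input. Otherwise take its solution (for arc deletions, the tails of the deleted arcs) and add the next vertex. We may thus assume that we are given a set $X$ of at most $k+1$ vertices that meets all forbidden paths or cycles.

## 2. Sorting the arcs of a cut

Let $D$ be a digraph, possibly with parallel arcs, and let $s\neq t$ be vertices. An *$st$-set* is a vertex set that contains $s$ but not $t$. We write $\delta^+(S)$ for the set of arcs leaving $S$. An arc or path is *inside* $S$ if all its vertices are in $S$, and *outside* $S$ if none is.

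A *list* is a nonempty sequence of distinct arcs. It is *sorted for $S$* if it contains an arc of $\delta^+(S)$, its *pivot*, such that all earlier arcs are inside $S$ and all later arcs are outside $S$.

A *system* is a set of pairwise arc-disjoint lists. It is *complete* for an $st$-set $S$ if

1. all its lists are sorted for $S$, and
2. they are also sorted, with the same pivots, for some $st$-set $R$ such that $\delta^+(R)$ is exactly the set of pivots.

The pivots of a complete system form an $st$-cut contained in $\delta^+(S)$. In particular, if $\delta^+(S)$ is an inclusion-minimal cut, then all its arcs are pivots.

**Theorem 5.** Given $D,s,t$, integers $k\ge r\ge0$ and a system $\mathcal L_0$ of at most $k$ lists, one can compute $(k\log n)^{O(r+1)}$ systems in time $O^*((k\log n)^{O(r+1)})$. Each contains $\mathcal L_0$ and has at most $k$ lists, and the following holds.

Let $S$ be an $st$-set with $|\delta^+(S)|\le k$. Suppose that the lists of $\mathcal L_0$ are sorted for $S$, and that their pivots include all but at most $r$ arcs of $\delta^+(S)$. Then one of the computed systems is complete for $S$.

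Except in Section 5, we use only the case $\mathcal L_0=\emptyset$, $r=k$.

### 2.1 The algorithm

A *block* is a directed path with at least one arc. A *row* is a nonempty sequence of blocks. It is *atomic* if each of its blocks is a single arc, so atomic rows can be viewed as lists. A *state* is a set of rows in which all blocks are pairwise arc-disjoint. Arcs that lie in no block are *free*.

The initial state is $\mathcal L_0$. Its rows are never changed. All other rows are called *new*.

A state has the following *tracks*. Each is a sequence of vertex sets, called *terms*.

- There are two one-term tracks, $(\{s\})$ and $(\{t\})$.
- An atomic row gives two tracks of singletons: the sequence of its tails and the sequence of its heads.
- A non-atomic row gives one track: the sequence of vertex sets of its blocks.

Consider an ordered pair of tracks $(P_1,P_2,\dots)$ and $(Q_1,Q_2,\dots)$, possibly equal. Call $(i,j)$ *linked* if a path of free arcs, possibly of length zero, leads from $P_i$ to $Q_j$. A linked pair $(i,j)$ is *extreme* if no other linked pair $(i',j')$ has $i'\le i$ and $j'\ge j$.

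The extreme pairs can be listed as $(i_1,j_1),(i_2,j_2),\dots$ with both coordinates strictly increasing. For each $\ell$, fix a path $J_\ell$ of free arcs from some $a_\ell\in P_{i_\ell}$ to some $b_\ell\in Q_{j_\ell}$.

These paths are pairwise vertex-disjoint. Indeed, if $J_\ell$ met $J_{\ell'}$ with $\ell<\ell'$, then $(i_\ell,j_{\ell'})$ would be linked, and $(i_\ell,j_\ell)$ would not be extreme.

There are four kinds of move. Moves that would create an empty row are not allowed.

- **Atomize.** Choose a non-atomic row and a direction, forward or backward. Replace each block by its arcs, listed in that direction.
- **Halve.** Choose a non-atomic row, a direction and an integer $0\le h\le\log n$. Cut each block, starting at its first vertex, into pieces of $2^h$ arcs (the last may be shorter). Number the pieces $0,1,2,\dots$ along the block. Replace each block by its pieces, listed in the chosen direction. Then separate the row into two subsequences, the even-numbered and the odd-numbered pieces.
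- **Split.** Choose an ordered pair of tracks, and choose one of the two that comes from a non-atomic row. If it is the first track, cut block $i_\ell$ of that row at $a_\ell$, for every $\ell$ such that $a_\ell$ is an interior vertex of that block. If it is the second, use $j_\ell$ and $b_\ell$ instead. Discard the uncut blocks of the row. Replace the row by the row of first parts and the row of second parts, both in the inherited order.
- **Add.** Choose an ordered pair of tracks, a prime $M$ among the first $\lceil k\log n\rceil$ primes, and a residue class modulo $M$. Add the row formed by those $J_\ell$ that have $\ell$ in this class and contain at least one arc, in order of increasing $\ell$.

The algorithm tries all sequences of at most $4r$ moves. In each state reached, it outputs every system of at most $k$ lists that consists of $\mathcal L_0$ and some of the new atomic rows.

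A move increases the number of rows by at most one. So each state has $O(k)$ tracks and at most $4r$ new rows. It therefore has $(k\log n)^{O(1)}$ moves and at most $2^{4r}$ outputs, each computable in polynomial time. This gives the bounds in Theorem 5.

### 2.2 Correctness

Fix $S$ as in the theorem. An *exit* is an arc leaving $S$, and an *entry* is an arc entering $S$. Both are called *crossing* arcs.

A row is *good* if it has a block containing a crossing arc, called its *centre*, such that all earlier blocks are inside $S$ and all later blocks are outside $S$. A state is *good* if all its rows are good and its new rows together contain at most as many entries as exits. The initial state is good.

In a good state, the new rows contain at most $r$ exits, hence at most $2r$ crossing arcs. So there are at most $2r$ new rows, and
$$\Phi=\#\{\text{new rows}\}+\#\{\text{new atomic rows}\}\le4r.$$
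Initially $\Phi=0$, and every move increases $\Phi$. Theorem 5 therefore follows from this claim.

**Claim.** In a good state, either some move leads to a good state, or the atomic rows whose centre is an exit form a complete system for $S$.

*Proof.* **Step 1: centres with ends on different sides.** Suppose that the centre of some non-atomic row has exactly one end in $S$. Choose the forward direction if this is its first vertex, and the backward direction otherwise.

If the centre has only one crossing arc, Atomize gives a good row.

Otherwise, let $h$ be largest such that the crossing arcs of the centre do not all lie in one piece of length $2^h$. By maximality, they lie in two pieces numbered $2j$ and $2j+1$, and each of these contains at least one. Pieces with smaller numbers lie on the side of the centre's first vertex. Pieces with larger numbers lie on the side of its last vertex. So Halve gives two good rows, with these two pieces as centres.

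Neither move changes the set of crossing arcs in the state. The resulting state is good.

**Step 2: left and right terms.** We may now assume that every block of a non-atomic row has both ends on the same side. Call its term *left* if the ends are in $S$, and *right* otherwise. Call a singleton term left if its vertex is in $S$, and right otherwise. Since all rows are good, every track has these properties:

- Its left terms precede its right terms.
- A left term is contained in $S$, unless it comes from the centre of a non-atomic row. In that case it is the last left term.
- A right term is disjoint from $S$, unless it comes from the centre of a non-atomic row. In that case it is the first right term.

Let $R$ be the set of vertices reachable from left terms along free arcs.

Suppose that $R$ meets no right term. Then $R$ is an $st$-set, and no free arc leaves it. Every block of a non-atomic row is inside or outside $R$. The sets $R$ and $S$ agree on all vertices of atomic rows. Hence the atomic rows whose centre is an exit form a complete system, as witnessed by $R$.

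**Step 3: a free path from left to right.** Otherwise, a path of free arcs leads from a left term $P_i$ of some track to a right term $Q_j$ of some track. For these two tracks, take an extreme pair $(i_c,j_c)$ with $i_c\le i$ and $j_c\ge j$. Then $P_{i_c}$ is left and $Q_{j_c}$ is right. By Step 2,
$$a_\ell\in S\ \text{ for }\ell<c,\qquad b_\ell\notin S\ \text{ for }\ell>c.\tag{2}$$

Suppose $a_c\notin S$. Then $P_{i_c}$ comes from a centre with both ends in $S$, and $a_c$ is an interior vertex of it. Split cuts this centre into two parts, each containing a crossing arc. Both resulting rows are good, and the discarded blocks contain no crossing arc. So the resulting state is good. The case $b_c\in S$ is symmetric.

It remains to treat the case $a_c\in S$ and $b_c\notin S$. Then $J_c$ has one more exit than it has entries. Let $I$ be the set of indices $\ell\ne c$ such that $J_\ell$ contains an exit. The paths are disjoint, so $|I|<k$.

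The positive integer $\prod_{\ell\in I}|\ell-c|$ is less than $n^k$, so it has fewer than $k\log n$ prime divisors. Choose an allowed prime $M$ that does not divide it, and apply Add with the residue class of $c$.

In the added row, only $J_c$ contains an exit. By (2), each earlier block starts in $S$, so it is inside $S$. Each later block ends outside $S$, so it is outside $S$. The row is therefore good and has more exits than entries. The resulting state is good. ∎

### 2.3 Proof of Theorem 3

Apply Theorem 5 with $\mathcal L_0=\emptyset$ and $r=k$. For each system, form $A$ as follows. A list $(u_1,v_1),\dots,(u_m,v_m)$ contributes the arcs
$$(s,u_1),\ (v_1,u_2),\ \dots,\ (v_{m-1},u_m),\ (v_m,t).$$
None of these arcs leaves an $st$-set for which the list is sorted.

Let $Z$ be a minimal $st$-cut with $|Z|\le k$, and let $S$ be the set reachable from $s$ in $D-Z$. Then $Z=\delta^+(S)$. Take a system that is complete for $S$, with witness $R$. It has $|Z|$ lists, and $\delta^+(R)=Z$.

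No arc of $A$ leaves $R$, so $Z$ is an $st$-cut of $D+A$. The lists give $|Z|$ walks from $s$ to $t$ in $D+A$ that share no arc of $D$. So $Z$ is a minimum cut. The running time follows from (1). ∎

## 3. Optimizing over sorted lists

### 3.1 Monotone constraints

A *monotone constraint* on two distinct variables with linearly ordered domains is a $0/1$-valued function that is nondecreasing in both arguments, after possibly reversing one or both orders. It is satisfied when its value is $1$.

**Lemma 6.** Consider $q$ variables whose domains are linearly ordered sets of weighted values, and $c$ monotone constraints. A satisfying assignment of minimum total weight, if there is one, can be found in time $O^*((c+q)^{O(q)})$.

*Proof.* Regard the domains as disjoint and nonempty, with $N$ values in total. We consider partitions of the domains into intervals. The *mixed graph* of a partition has the intervals as vertices. It joins $I$ and $J$ if some constraint is non-constant on $I\times J$.

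We first construct a sequence of partitions that starts with the singletons and ends with the $q$ whole domains. Each step merges two consecutive intervals, and all mixed graphs have maximum degree at most $d=8c+2q$.

For each constraint separately, orient the two orders so that it is nondecreasing. Its *border* is the set of satisfying pairs $(a,b)$ for which no satisfying pair $(a',b')$ has both $a'<a$ and $b'<b$. The *border graph* of a partition joins $I$ and $J$ if $I\times J$ meets the border of some constraint.

The mixed graph is a subgraph of the border graph. Indeed, a non-constant rectangle contains a satisfying pair that becomes violating when one coordinate is decreased by one step. By monotonicity, such a pair is in the border.

Suppose that the current partition has $m$ intervals. The rectangles of one constraint form a grid with fewer than $m$ increasing diagonals. At most one rectangle on each diagonal meets the border. So the border graph has at most $cm$ edges.

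If $m\ge2q$, there are $m-q\ge m/2$ pairs of consecutive intervals, and each interval is in at most two pairs. Some pair therefore has total border degree at most $4cm/(m/2)=8c$. Merge it. If $q<m<2q$, merge any consecutive pair.

A merge identifies two vertices of the border graph and increases no other degree. So every non-singleton interval always has border degree at most $d$. A singleton has mixed degree at most $c$, because a monotone constraint with one argument fixed changes value at most once. This proves the degree bound.

A *box* is a set of intervals of the current partition, at most one from each domain. Its *value* is the minimum weight of a choice of one element per interval that satisfies all constraints among the variables involved, or $\infty$ if there is no such choice.

For each partition, we compute the values of all boxes that are connected in the mixed graph. There are at most $N(d+1)^{2q}$ of them, since each is the vertex set of a walk of length less than $2q$.

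These values determine the value of any box. Split the box into connected components. Every constraint between different components is constant on the relevant rectangle. If one of these constants is $0$, the value is $\infty$. Otherwise it is the sum of the values of the components.

In the first partition, the connected boxes are single values. After a merge $I=I'\cup I''$, a box containing $I$ has the smaller of the two values obtained by replacing $I$ with $I'$ or with $I''$. Other boxes keep their values. In the last partition, the box of all domains gives the optimum, and backtracking gives an assignment. ∎

### 3.2 Items with several copies

The following observation is immediate from the definition of $W'$.

**Observation 7.** Let $<_1$ and $<_2$ be linear orders on a finite set $W$. Let $W'$ consist of those $z\in W$ for which no $u\in W$ satisfies both $u<_1z$ and $z<_2u$. Then the two orders agree on $W'$.

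A *layered network* consists of the following data:

- a digraph $D$ with vertices $s\neq t$;
- a set $U$ of nonnegatively weighted *items*, and a set of *layers*;
- for each item $u$ and layer $a$, an arc $u^a$ of $D$, all these arcs being distinct;
- for each two distinct layers $a,b$, a *forbidden combination* $(\sigma,\tau)\in\{\text{inside},\text{outside}\}^2$.

For $Y\subseteq U$, let $E(Y)$ be the set of all arcs $u^a$ with $u\in Y$.

An $st$-set $S$ is *coupled* if no item realizes a forbidden combination. That is, for $a,b,\sigma,\tau$ as above, no item $u$ has $u^a$ in position $\sigma$ and $u^b$ in position $\tau$ relative to $S$.

Suppose $\delta^+(S)\subseteq E(U)$. The *pattern* of a system that is complete for $S$ records the layer of each list's pivot. It also records the partition of the lists into *classes*, two lists being in the same class when their pivots belong to the same item.

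**Proposition 8.** Let $S$ be an unknown coupled $st$-set in a given layered network, with $\delta^+(S)\subseteq E(Z)$ for an unknown set $Z$ of at most $k$ items. Suppose we are given a system of $k^{O(1)}$ lists that is complete for $S$, together with its pattern. Then in time $O^*(k^{O(k)})$ we can find $Y\subseteq U$ such that $E(Y)$ is an $st$-cut, $|Y|\le|Z|$ and $w(Y)\le w(Z)$.

*Proof.* If the system is empty, then $Y=\emptyset$ works. Assume it is not.

**Cuts as constraints.** Consider choosing one arc $x_L$ from each list $L$. Let $\mathrm{Left}(x_L)$ consist of $s$, the tail of $x_L$, and the ends of all earlier arcs of $L$. Let $\mathrm{Right}(x_L)$ consist of $t$, the head of $x_L$, and the ends of all later arcs. For each ordered pair of lists $L,L'$, possibly equal, impose this condition:

> $C_{L,L'}$: no path that avoids all arcs of the system leads from $\mathrm{Left}(x_L)$ to $\mathrm{Right}(x_{L'})$. Paths of length zero count.

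For $L\ne L'$, the condition is nonincreasing in the position of $x_L$ and nondecreasing in that of $x_{L'}$.

The pivots satisfy all these conditions. Indeed, the witness $R$ of completeness contains their Left sets and avoids their Right sets, and only pivots leave $R$.

Conversely, suppose a choice satisfies all the conditions. Let $R'$ be the set reachable from its Left sets without using arcs of the system. It avoids all Right sets, so it is an $st$-set. An arc before $x_L$ has its head in $R'$, and an arc after $x_L$ has its tail outside $R'$. So only chosen arcs leave $R'$, and the chosen arcs form an $st$-cut.

**One variable per class.** Consider a class, and let $z\in Z$ be the unknown item of its pivots. Write $a(L)$ for the layer of the pivot of $L$. These layers are distinct within the class, since the lists are arc-disjoint.

Let $W$ be the set of items $u$ with $u^{a(L)}\in L$ for every list $L$ of the class. Then $z\in W$, and each of these lists orders $W$. If $u$ precedes $z$ in the order of $L$, then $u^{a(L)}$ is inside $S$. If $u$ follows $z$, then $u^{a(L)}$ is outside $S$.

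Fix one list $L^*$ of the class, and take any other list $L$ of the class. Reverse one or both of their orders as dictated by the forbidden combination for $a(L^*)$ and $a(L)$. Coupling then says that no item precedes $z$ in the first order and follows it in the second. By Observation 7, we can shrink $W$, keeping $z$, so that the original orders of $L^*$ and $L$ are equal or opposite on $W$. Do this for every $L$.

Introduce a variable $y$ with domain $W$, ordered by $L^*$. Put $x_L=y^{a(L)}$ for every list of the class.

Conditions within one class now involve a single variable, and we delete the values that violate them. The other conditions are $k^{O(1)}$ monotone constraints on at most $|Z|$ variables. The items of the pivots form a satisfying assignment of weight at most $w(Z)$. Apply Lemma 6, and let $Y$ be the set of items in the resulting assignment. ∎

## 4. Weighted Multicut: proof of Theorem 1

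The edge version reduces to the vertex version by subdividing the edges and making the original vertices undeletable. So let $G$ be the graph and $U$ its set of deletable vertices. Let $X$ be given by iterative compression, and fix an optimal solution $Z$.

Whenever we guess that a vertex is in $Z$, we add it to the output and remove it from $G$, $U$, $X$ and $Z$. We also remove the terminal pairs that contain it.

First guess $X\cap Z$, so that afterwards $X\cap Z=\emptyset$. Let $C_1,\dots,C_p$ be the components of $G-Z$ that meet $X$, and guess the sets $X_i=X\cap C_i$. This takes $k^{O(k)}$ branches. Note that $N(C_i)\subseteq Z$.

Let $\vec G$ be the usual split digraph. It has an arc $e_v=(v^-,v^+)$ for each vertex $v$, and arcs $(u^+,v^-)$ and $(v^+,u^-)$ for each edge $uv$. For $C\subseteq V(G)$, write $N[C]=C\cup N(C)$ and define
$$C^{\to}=\{v^-:v\in N[C]\}\cup\{v^+:v\in C\},$$
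$$C^{\leftarrow}=\{v^-:v\notin C\}\cup\{v^+:v\notin N[C]\}.$$
Directly from the definitions,
$$\delta^+(C^\to)=\delta^+(C^\leftarrow)=\{e_v:v\in N(C)\},\tag{3}$$
$$e_v\text{ is inside }C^\to\iff v\in C\iff e_v\text{ is outside }C^\leftarrow.\tag{4}$$

### 4.1 Making the total boundary linear

The sum $\sum_i|N(C_i)|$ may be of order $k^2$. We first reduce it.

**Lemma 9.** With $(k\log n)^{O(k)}$ branches, we can guess a subset of $Z$ after whose removal $\sum_i|N(C_i)|\le3k$.

*Proof.* For $z\in Z$, let $d(z)$ be the number of components $C_i$ adjacent to $z$. Given a colouring of these components with colours $1,2,3$, call $z$ *rainbow* if it is adjacent to components of all three colours.

Under a uniformly random colouring, $z$ fails to be rainbow with probability at most $3(2/3)^{d(z)}$. For every integer $d\ge0$ we have $3d(2/3)^d\le8/3$. So for some colouring, the sum of $d(z)$ over the non-rainbow vertices is at most $3k$. Guess this colouring. It remains to find the rainbow vertices, since removing them does not change the components $C_i$.

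Let $H_c$ be the union of the components of colour $c$. The sets $X\cap H_c$ are known. Build a digraph from $s$, $t$ and three copies of $\vec G$. In copy $c$, add the arcs $(s,x^-)$ for $x\in X\cap H_c$, and $(x^+,t)$ for $x\in X\setminus H_c$.

Let $S$ consist of $s$ and, for each $c$, the set $H_c^\to$ in copy $c$. By (3), $\delta^+(S)$ consists of the arcs $e_v^c$ with $v\in N(H_c)$, where the superscript denotes the copy. There are at most $3k$ of them. Using Theorem 5, guess a complete system for $S$.

Let $z$ be rainbow and let $c$ be a colour. There is a path in $G$ from $X\cap H_c$ to $X\setminus H_c$ whose only vertex in $Z$ is $z$. It gives a path from $s$ to $t$ whose only arc in $\delta^+(S)$ is $e_z^c$. The pivots form a cut, so $e_z^c$ is the pivot of some list $L_c$.

Let $W$ be the set of vertices $v$ with $e_v^c\in L_c$ for all three $c$. The lists give three orders on $W$. If $v$ precedes $z$ in the order of $L_c$, then $v\in H_c$ by (4). The sets $H_c$ are disjoint, so this happens for at most one $c$.

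Thus $z$ precedes each other element of $W$ in at least two of the three orders. At most one element of $W$ has this property, so the triple $(L_1,L_2,L_3)$ determines $z$.

Going through all triples of lists yields at most $(3k)^3$ candidates, which include every rainbow vertex. Guess the at most $k$ rainbow vertices among them. ∎

### 4.2 The network

Apply Lemma 9. Build a digraph $D$ from $s$, $t$ and $2p$ copies of $\vec G$. The copies are the layers, and we name them $(i,\to)$ and $(i,\leftarrow)$ for $1\le i\le p$. For each $i$, add these arcs:

- from $s$ to $x^-$ in layer $(i,\to)$, for each $x\in X_i$;
- from $u^+$ in layer $(i,\to)$ to $v^-$ in layer $(i,\leftarrow)$, for each terminal pair $(u,v)$;
- from $x^+$ in layer $(i,\leftarrow)$ to $t$, for each $x\in X_i$.

The items are the vertices $v\in U$. The arcs of item $v$ are the copies of $e_v$.

**If $E(Y)$ is an $st$-cut, then $Y$ is a multicut.** Suppose a path in $G-Y$ joins a terminal pair $(u,v)$. It contains some $x\in X_i$. Follow it from $x$ to $u$ in layer $(i,\to)$, take the arc of the pair, and follow it from $v$ to $x$ in layer $(i,\leftarrow)$. This extends to a path from $s$ to $t$ that avoids $E(Y)$.

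**The solution $Z$ gives a small cut.** Let $S$ consist of $s$, the set $C_i^\to$ in each layer $(i,\to)$, and the set $C_i^\leftarrow$ in each layer $(i,\leftarrow)$. No arc incident with $s$ or $t$ leaves $S$. The arc of a pair $(u,v)$ could leave $S$ only if $u,v\in C_i$, which is impossible because $Z$ is a multicut. By (3),
$$\delta^+(S)\subseteq E(Z)\qquad\text{and}\qquad|\delta^+(S)|=2\sum_i|N(C_i)|\le6k.$$

**The set $S$ is coupled.** For layers $(i,\to)$ and $(i,\leftarrow)$, forbid the combination (inside, inside). By (4), it does not occur. For layers with indices $i\ne j$, forbid the combination that, by (4), says $v\in C_i$ and $v\in C_j$. It does not occur because the components are disjoint. These choices depend only on the names of the layers.

Using Theorem 5 with parameter $6k$, guess a complete system for $S$. Guess its pattern, for which there are $k^{O(k)}$ possibilities. Proposition 8 returns a multicut $Y$ with $|Y|\le|Z|$ and $w(Y)\le w(Z)$. Together with the vertices already removed, it is an optimal solution.

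There are $(k\log n)^{O(k)}$ branches in total, and each takes time $O^*(k^{O(k)})$. By (1), this proves Theorem 1. ∎

## 5. Weighted DSFVS: proof of Theorem 2

By splitting vertices, it suffices to treat arc deletions. Subdivide each red arc into an undeletable red arc and a non-red arc, the latter inheriting its weight and deletability. Let $G$ be the resulting digraph and $U$ its set of deletable arcs. Let $X$ be given by iterative compression, and fix an optimal solution $Z$.

Order the strong components of $G-Z$ so that no arc of $G-Z$ goes to an earlier component. Every red arc then goes to a strictly later component. Let $C_1,\dots,C_p$ be the components that meet $X$, in this order. Guess the sets $X_i=X\cap C_i$.

We will describe $Z$ by $p$ cuts of size at most $2k$ each. Sorting them independently would take $O(k^2)$ moves. We make the cuts nested, which lets us derive most lists from lists already found.

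### 5.1 Nested minimal cuts

For $1\le i\le p$, build $D_i$ from $s$, $t$ and two copies of $G$, called layers $2i-1$ and $2i$. Superscripts denote layers. Add these arcs:

- $(v^{2i},v^{2i-1})$ for every vertex $v$;
- $(u^{2i-1},v^{2i})$ for every red arc $(u,v)$;
- for every $j$, every $x\in X_j$ and $a\in\{2i-1,2i\}$: the arc $(s,x^a)$ if $a\le2j-1$, and the arc $(x^a,t)$ otherwise.

An $st$-set of $D_i$ corresponds to a pair $(A,B)$ of subsets of $V(G)$, taken in layers $2i-1$ and $2i$ respectively. Call the pair *$i$-valid* if only copies of arcs of $Z$ leave this set. Equivalently:

- **(V1)** $B\subseteq A$, $\ A\cap X=\bigcup_{j\ge i}X_j$, and $B\cap X=\bigcup_{j>i}X_j$.
- **(V2)** Every red arc with its tail in $A$ has its head in $B$.
- **(V3)** $\delta_G^+(A)\cup\delta_G^+(B)\subseteq Z$.

The *cost* of a valid pair is the size of its cut, $|\delta_G^+(A)|+|\delta_G^+(B)|$.

An $i$-valid pair exists: let $A$ be the union of $C_i$ and all later strong components, and let $B=A\setminus C_i$. The cut of a minimum-cost $i$-valid pair is inclusion-minimal. Indeed, if a proper subset were a cut, the vertices reachable from $s$ after deleting it would give a cheaper $i$-valid pair.

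**Lemma 10.** There are sets $V_1\supseteq V_2\supseteq\dots\supseteq V_{2p}$ such that each $(V_{2i-1},V_{2i})$ is an $i$-valid pair of minimum cost.

*Proof.* Choose a minimum-cost $i$-valid pair $(A_i,B_i)$ for each $i$. Let $\varphi(v)$ count how many of these $2p$ sets contain $v$. Put $V_a=\{v:\varphi(v)\ge a\}$.

For $x\in X_j$ we have $\varphi(x)=2j-1$, which gives (V1).

Let $(u,v)$ be red with $\varphi(u)\ge2i-1$. Since $B_j\subseteq A_j$, the vertex $u$ lies in at least $i$ of the sets $A_j$. For each such $j$, the vertex $v$ lies in both $B_j$ and $A_j$. So $\varphi(v)\ge2i$, which gives (V2).

For an arc $(u,v)\notin Z$, every chosen set that contains $u$ also contains $v$. So $\varphi(v)\ge\varphi(u)$, which gives (V3).

Finally, an arc $(u,v)$ leaves exactly $\max(0,\varphi(u)-\varphi(v))$ of the sets $V_a$. It leaves at least that many of the original sets. So the total cost has not increased, and each new pair has minimum cost. ∎

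Fix these sets, and let $S_i$ be the $st$-set of $D_i$ given by $(V_{2i-1},V_{2i})$. Write $Z=\{z_1,\dots,z_m\}$. By nestedness,
$$I_j=\{a:z_j\in\delta_G^+(V_a)\}$$
is an interval of integers, possibly empty. Guess $m$ and $I_1,\dots,I_m$, using $k^{O(k)}$ branches.

The cut $\delta^+(S_i)$ is minimal. So a complete system for $S_i$ has exactly one list with pivot $z_j^a$ for each pair $(j,a)$ with $a\in I_j\cap\{2i-1,2i\}$, and no other lists. We call this list $L_{j,a}$, and we call $(j,a)$ its *name*.

### 5.2 Sharing lists between the cuts

**Lemma 11.** With $(k\log n)^{O(k\log k)}$ branches, we can guess complete systems for all of $S_1,\dots,S_p$, together with the names of their lists.

*Proof.* **Interpolation.** Suppose we know $L_{j,a'}$ and $L_{j,a''}$, and let $a'<a<a''$. Let $W$ be the set of arcs $e\in U$ with $e^{a'}\in L_{j,a'}$ and $e^{a''}\in L_{j,a''}$. It contains $z_j$.

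No arc of $W$ precedes $z_j$ in the order of $L_{j,a''}$ and follows it in the order of $L_{j,a'}$. Such an arc would be inside $V_{a''}$ and outside its superset $V_{a'}$. By Observation 7, we can shrink $W$, keeping $z_j$, so that the two orders agree.

In this common order, arcs before $z_j$ are inside $V_{a''}\subseteq V_a$. Arcs after $z_j$ are outside $V_{a'}\supseteq V_a$. Also $a\in I_j$. So the copy of $W$ in layer $a$ is a sorted list with pivot $z_j^a$. We obtained it without guessing.

**Processing the cuts.** Let $\nu(i)$ be the largest $h$ such that $2^h$ divides $i$. Process the indices $1,\dots,p$ in order of nonincreasing $\nu(i)$.

When processing $i$, consider every $j$ for which we already know lists $L_{j,a'}$ and $L_{j,a''}$ with $a'<2i-1$ and $a''>2i$. Interpolate lists for $j$ in layers $2i-1$ and $2i$.

Delete from these lists all arcs that occur in more than one of them. No pivot is deleted, since each list contains only one arc of $\delta^+(S_i)$ and these arcs are distinct. The result is a system $\mathcal L_0$ whose lists are sorted for $S_i$.

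Let $r_i$ be the number of names still missing for $S_i$. Apply Theorem 5 to $D_i$ and $\mathcal L_0$, with parameters $2k$ and $r_i$. Guess a complete system and the names of its $r_i$ additional lists. This takes $(k\log n)^{O(r_i+1)}$ branches.

**Counting.** Fix $j$. The set $T_j=\{i:I_j\cap\{2i-1,2i\}\ne\emptyset\}$ is an interval. Let $i\in T_j$ and $h=\nu(i)$.

If both $i-2^h$ and $i+2^h$ lie in $T_j$, then both were processed before $i$, because they are divisible by $2^{h+1}$. In that case $j$ contributes nothing to $r_i$.

Otherwise, $i$ is the smallest or the largest multiple of $2^h$ in $T_j$. There are at most two such $i$ for each $h$, and $j$ contributes at most $2$ to each $r_i$. Therefore
$$\sum_{i=1}^p(r_i+1)\le4k(1+\log p)+p=O(k\log k).\qquad∎$$

### 5.3 Finishing the proof

Let $D$ be the union of $D_1,\dots,D_p$, sharing only $s$ and $t$. Regard it as a layered network with item set $U$ and layers $1,\dots,2p$. Put $S=\bigcup_iS_i$, so that $\delta^+(S)\subseteq E(Z)$.

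For layers $a<b$, forbid the combination "outside in layer $a$, inside in layer $b$". Since $V_a\supseteq V_b$, the set $S$ is coupled.

The union of the systems from Lemma 11 is complete for $S$, as witnessed by the union of their witnesses. It has $O(k^2)$ lists, and the names give its pattern. Proposition 8 finds, in time $O^*(k^{O(k)})$, a set $Y\subseteq U$ such that $E(Y)$ is an $st$-cut, $|Y|\le|Z|$ and $w(Y)\le w(Z)$.

Suppose $G-Y$ has a cycle through a red arc $(u,v)$. The cycle contains some $x\in X_i$. Following it gives a path
$$s\to x^{2i-1}\leadsto u^{2i-1}\to v^{2i}\leadsto x^{2i}\to t$$
that avoids $E(Y)$, a contradiction. So $Y$ is an optimal solution.

By (1), the number of branches is $2^{O(k\log^2k)}n^{o(1)}$. This proves Theorem 2. ∎

## 6. Proof of Corollary 4

**Multiway Cut** is a special case of Multicut.

**GFVS.** We use the following result of Cygan, Pilipczuk and Pilipczuk [6], in the weighted form given in [13, Section 4]. With group operations supplied by an oracle, weighted GFVS can be solved deterministically in time $O^*(2^{O(k\log k)})$, using that many calls to weighted vertex Multiway Cut on instances of polynomial size and parameter at most $k$. Answer these calls with Theorem 1.

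**Directed $st$-Cut.** Use a single layer, with the deletable arcs as items. Every $st$-set is then coupled. Let $S$ be the set reachable from $s$ after deleting an optimal solution. Apply Theorem 5 and Proposition 8.

**Almost 2-SAT.** Here we delete clauses of a 2-CNF formula to make it satisfiable. Iterative compression over the clauses gives a set $X$ of at most $2k+2$ variables such that the clauses avoiding $X$ are satisfiable. Fix an optimal solution $Z$ and an assignment that satisfies all other clauses. Guess its values on $X$.

Take the implication digraph, in which a clause $u=(a\vee b)$ gives arcs $u^1=(\bar a,b)$ and $u^2=(\bar b,a)$. For each true literal $a$ over $X$, add $(s,a)$ and $(\bar a,t)$. The items are the deletable clauses.

Let $S$ consist of $s$ and all true literals. Then $\delta^+(S)\subseteq E(Z)$, so $|\delta^+(S)|\le2k$. The arcs $u^1$ and $u^2$ are never both inside $S$, so $S$ is coupled. Guess a complete system and its pattern, and obtain $Y$ from Proposition 8.

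After deleting $E(Y)$, no two complementary literals $a,\bar a$ are both reachable from $s$, because a path from $s$ to $\bar a$ mirrors to a path from $a$ to $t$. Set all reachable literals to true. This assigns every variable of $X$, and satisfies every remaining clause that contains an assigned variable. The other remaining clauses contain only unassigned variables and avoid $X$, so they can be satisfied too. Hence $Y$ is an optimal solution. ∎

## 7. Open questions

Following one random branch in Theorem 3 takes polynomial time and succeeds with probability $(k\log n)^{-O(k)}$. Unlike the probability in the randomized theorem of [10], this depends on $n$. By (1), the dependence is absorbed into our running times, but it would be interesting to remove it. We also leave open whether Theorem 2 can be improved to $O^*(2^{O(k\log k)})$, and whether Multicut can be solved in time $O^*(2^{O(k)})$.

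## References

1. A. Anand, T. Saranurak, B. Wang. Strong connectivity oracle for multiple failures via rooted flow-augmentation. arXiv:2611.10191, 2026.
2. É. Bonnet, C. Geniet, E. J. Kim, S. Thomassé, R. Watrigant. Twin-width III: Max Independent Set, Min Dominating Set, and Coloring. ICALP 2021.
3. N. Bousquet, J. Daligault, S. Thomassé. Multicut is FPT. *SIAM J. Comput.*, 2018.
4. R. Chitnis, M. Cygan, M. Hajiaghayi, D. Marx. Directed Subset Feedback Vertex Set is fixed-parameter tractable. *ACM Trans. Algorithms*, 2015.
5. H. Chu, Y. Liu, D. Lokshtanov, J. Peng, K. Tian, M. Xiao. Faster parameterized Vertex Multicut. arXiv:2602.13981, 2026.
6. M. Cygan, M. Pilipczuk, M. Pilipczuk. On Group Feedback Vertex Set parameterized by the size of the cutset. *Algorithmica*, 2016.
7. S. Guillemot, D. Marx. Finding small patterns in permutations in linear time. SODA 2014.
8. M. Hatzel, L. Jaffke, P. T. Lima, T. Masařík, M. Pilipczuk, R. Sharma, M. Sorge. Fixed-parameter tractability of Directed Multicut with three terminal pairs parameterized by the size of the cutset: twin-width meets flow-augmentation. SODA 2023.
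9. Y. Iwata, M. Wahlström, Y. Yoshida. Half-integrality, LP-branching, and FPT algorithms. *SIAM J. Comput.*, 2016.
10. E. J. Kim, S. Kratsch, M. Pilipczuk, M. Wahlström. Flow-augmentation I: Directed graphs. *J. ACM*, 2025. arXiv:2111.03450.
11. E. J. Kim, S. Kratsch, M. Pilipczuk, M. Wahlström. Flow-augmentation II: Undirected graphs. arXiv:2007.09018.
12. E. J. Kim, S. Kratsch, M. Pilipczuk, M. Wahlström. Flow-augmentation III: Complexity dichotomy for Boolean CSPs parameterized by the number of unsatisfied constraints. arXiv:2207.07422.
13. E. J. Kim, T. Masařík, M. Pilipczuk, R. Sharma, M. Wahlström. On weighted graph separation problems and flow-augmentation. *SIAM J. Discrete Math.*, 2024. Bounds and section numbers refer to arXiv:2208.14841.
14. M. Kundu, S. Nandi, A. Rai, Sahiba, S. Saurabh, R. Saxena. Parameterized algorithms for obstruction hitting with exact weight constraint. arXiv:2612.00751, 2026.
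15. D. Marx, I. Razgon. Fixed-parameter tractability of Multicut parameterized by the size of the cutset. *SIAM J. Comput.*, 2014.
16. B. Reed, K. Smith, A. Vetta. Finding odd cycle transversals. *Oper. Res. Lett.*, 2004.
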